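# Zeros of the mean Euler characteristic and percolation of Gaussian fields in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The zeros of the mean Euler characteristic of a random set are widely used as estimates of its percolation thresholds. We determine the relation for smooth isotropic Gaussian fields with covariance $K(|x-y|^2/2)$ in high dimension $d$. When $k$ and $d-k$ tend to infinity, the threshold for percolation of $k$-dimensional surfaces is $\kappa z_k+o(\sqrt d)$. Here $z_k$ is the $k$th zero and $\kappa=\frac12\int_0^\infty\sqrt{K''}$. When $k/d$ stays away from $0$ and $1$, the error is $O(\log d)$. One has $\kappa\ge1$, with equality only for the Bargmann–Fock field. We also show that the ordinary critical level lies between $(2-o(1))\kappa\sqrt d$ and an absolute constant times $\kappa\sqrt d$.

## 1. Introduction

Let $f$ be the smooth centred Gaussian field on $\mathbb R^d$ with
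$$\mathbb E f(x)f(y)=K(|x-y|^2/2),\qquad K(t)=\int_0^\infty e^{-\sigma t}\,\nu(d\sigma).$$
We assume that $\nu$ is a probability measure on $(0,\infty)$ with all moments finite, and that $K(t)\le C(1+t)^{-\beta}$ for some $\beta>0$. By Schoenberg's theorem these are, apart from the smoothness and decay conditions, all normalized isotropic covariances that are valid in every dimension. The choice $K(t)=e^{-t}$ gives the Bargmann–Fock field.

The excursion set $Z_\ell=\{f\ge\ell\}$ has mean Euler characteristic per unit volume
$$(2\pi)^{-(d+1)/2}|K'(0)|^{d/2}e^{-\ell^2/2}H_{d-1}(\ell),$$
where $H_{d-1}$ is the probabilists' Hermite polynomial. See Adler–Taylor [1] and Rataj [13]. Its zeros $z_1>\dots>z_{d-1}$ do not depend on $K$. We ask what this local quantity says about the global topology of $Z_\ell$.

### Previous results

Mecke and Wagner [9] and Neher, Mecke and Wagner [12] proposed zeros of the mean Euler characteristic as estimates of percolation thresholds. Bobrowski and Skraba [2] asked whether the $k$th zero is connected to the threshold for giant $k$-cycles. Their simulations for $d\le4$, which include the Bargmann–Fock field, suggested an approximate and possibly universal agreement. To my knowledge, rigorous agreement is known only in self-dual situations, where $k=d/2$ and symmetry fixes both numbers; see [6, 11, 15].

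Let $\ell_c(d)$ be the supremum of the levels at which $Z_\ell$ almost surely has an unbounded component.

- Molchanov and Stepanov [10] gave conditions for $\ell_c$ to be finite.
- One has $\ell_c(2)=0$ in great generality [11].
- Duminil-Copin, Rivera, Rodriguez and Vanneuville [5] proved $\ell_c(d)>0$ for $d\ge3$, for a class of rapidly decorrelating fields that includes Bargmann–Fock.
- Rivera proved positivity for monochromatic waves in high dimension (see [5, §1.2]).
- For the discrete Gaussian free field, Drewitz and Rodriguez [4] found the high-dimensional asymptotics of the critical level.

I know of no earlier result giving the growth of $\ell_c(d)$ for a smooth field.

### New results

Write $x=(x',x'')\in\mathbb R^k\times\mathbb R^{d-k}$. All homology has coefficients in $\mathbb Z/2$. A **$k$-crossing at scale $L$** is a singular $k$-chain in $\{|x''|\le L\}$, with boundary in $\{|x'|\ge L\}$, whose projection is nonzero in $H_k(\mathbb R^k,\mathbb R^k\setminus\{0\})$. For $k=1$ this amounts to a path crossing a cylinder. Define
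$$\ell_k^-=\sup\{\ell:\text{a.s. }Z_\ell\text{ contains a $k$-crossing at every large scale}\},$$
$$\ell_k^+=\inf\{\ell:\text{a.s. }Z_\ell\text{ contains no $k$-crossing at any large scale}\}.$$
Then $\ell_k^-\le\ell_k^+$. Finally, put
$$\kappa=\frac12\int_0^\infty\sqrt{K''(t)}\,dt.$$

**Theorem 1.** Fix $K$ and let $d\to\infty$.

(a) If $\min(k,d-k)\to\infty$, then $\ell_k^\pm=\kappa z_k+o(\sqrt d)$.

(b) For each $\theta>0$, uniformly for $\theta d\le k\le(1-\theta)d$,
$$\ell_k^\pm=\kappa z_k+O(\log d).$$

(c) For fixed $k\ge2$,
$$2\kappa\le\liminf\frac{\ell_k^-}{\sqrt d}\le\limsup\frac{\ell_k^+}{\sqrt d}\le2\kappa+C(K)\sqrt{\frac{\log k}{k}}.$$

**Theorem 2.** There is an absolute constant $C_0$ such that
$$(2-o(1))\,\kappa\sqrt d\le\ell_c(d)\le C_0\,\kappa\sqrt d.$$
The upper bound holds in every dimension.

Cauchy–Schwarz gives $K'^2\le KK''$. Hence
$$\frac12\int_T^\infty\sqrt{K''}\ge\sqrt{K(T)}.\tag{1}$$
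In particular $\kappa\ge1$, with equality only when $\nu$ is a point mass. So in this class **the Euler characteristic prediction is asymptotically correct exactly for the Bargmann–Fock field**, up to scaling. For every other field it is off by the same factor $\kappa$ in all the degrees covered by (a). For $K(t)=(1+t)^{-\gamma}$ one finds $\kappa=\sqrt{1+1/\gamma}$. Since $z_1\sim2\sqrt d$, the prediction can underestimate the ordinary critical level by an arbitrarily large factor.

**Theorem 3.**

(a) If $K$ decays faster than every power, Theorem 1 also holds for the giant-cycle thresholds on the torus considered in [2] and defined in §7.

(b) For the monochromatic random wave, Theorem 1 holds with $\kappa=1$, and $(2-o(1))\sqrt d\le\ell_c(d)\le C\sqrt d$ for large $d$.

I expect that $\ell_c(d)\sim2\kappa\sqrt d$, but I do not prove the matching upper constant. Nor do I prove $\ell_k^-=\ell_k^+$ in fixed dimension.

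### Method

We start with a $k$-dimensional surface in a heavily smoothed version of $f$ and remove the smoothing in small steps. At each step we move every point of the surface in a direction where the Hessian is large. For a single point this is Subag's Hessian algorithm for spherical spin glasses [16], and $2\kappa$ is the analogue of the algorithmic threshold in [8, 16].

For a $k$-dimensional surface the directions must be chosen continuously. This is possible if we settle for the $(k+2)$nd eigenvalue, which lies near a Hermite zero. Regions with an atypical Hessian form small islands that the surface can avoid. Duality then gives the matching upper bounds.

### Standard tools

We use Dudley's entropy bound and the Borell–TIS inequality [1], the latter in the following form.

**(G1)** Let $X_1,\dots,X_n$ be jointly Gaussian, centred, bounded processes. Suppose that $\sum_j\sup_{s,s'}|\operatorname{Cov}(X_i(s),X_j(s'))|\le v$ for each $i$. Then $\sum_i\sup|X_i|$ is the supremum of a Gaussian process of variance at most $vn$. It therefore exceeds its mean by $r$ with probability at most $e^{-r^2/(2vn)}$.

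We also use a decoupling inequality [3, Theorem 1].

**(G2)** Let $X_1,\dots,X_n$ be jointly Gaussian centred vectors. Suppose that their joint covariance matrix is at most $p$ times its block diagonal. Then for Borel sets $A_i$,
$$\mathbb P(X_i\in A_i\text{ for all }i)\le\prod_i\mathbb P(X_i\in A_i)^{1/p}.$$

Unless stated otherwise, $c$ and $C$ depend only on $K$. Balls are closed.

## 2. Eigenvalues and Hermite zeros

Let $h_1>\dots>h_d$ be the zeros of $H_d$. The following facts are classical (see [17]).

- One has $h_k>z_k>h_{k+1}$, $z_{d-k}=-z_k$ and $|h_i|\le\sqrt{4d+2}$.
- The points $h_i/\sqrt d$ follow the semicircle law on $[-2,2]$ asymptotically. Consequently $h_1\sim2\sqrt d$, and $h_i-h_j=o(\sqrt d)$ whenever $i-j=o(d)$.
- For $\theta d\le i\le(1-\theta)d$ one has $h_i-h_{i+1}\le C_\theta/\sqrt d$. This follows from Sturm comparison for the equation $y''+(d+\frac12-\frac{x^2}4)y=0$.

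A GOE matrix $G$ has off-diagonal variance $1$ and diagonal variance $2$. Its ordered eigenvalue vector $\lambda(G)$ has density proportional to $e^{-U}$ on $\{\lambda_1>\dots>\lambda_d\}$, where
$$U(\lambda)=\frac{|\lambda|^2}4-\sum_{i<j}\log(\lambda_i-\lambda_j).$$
Set $U=\infty$ elsewhere. This function is convex. As Stieltjes observed, Hermite's equation gives $\nabla U(h)=0$. So, with $\xi=\lambda-h$ and $y_{ij}=(\xi_i-\xi_j)/(h_i-h_j)$,
$$W(\lambda):=U(\lambda)-U(h)=\frac{|\xi|^2}4+\sum_{i<j}\big(y_{ij}-\log(1+y_{ij})\big).\tag{2}$$
All terms are nonnegative. Define
$$q_j(E)=\min\{\lambda_j:W(\lambda)\le E\}\le h_j.$$

**Lemma 4.**

(i) $\mathbb P(W(\lambda(G))>E)\le2^de^{-E/2}$.

(ii) If $m\ge1$ and $j+m-1\le d$, then $q_j(E)\ge h_{j+m-1}-2\sqrt{E/m}$.

(iii) If $\theta d\le j\le(1-\theta)d$, $d\le E\le d^{3/2}$ and $d$ is large, then $q_j(E)\ge h_j-C_\theta\sqrt{(E\log d)/d}$.

*Proof.* (i) Convexity gives $W(h+\xi/2)\le W(h+\xi)/2$. Hence $\int e^{-W/2}\le2^d\int e^{-W}$, that is, $\mathbb Ee^{W/2}\le2^d$. Apply Markov's inequality.

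(ii) The number $\lambda_j$ is at least the average of $\lambda_j,\dots,\lambda_{j+m-1}$. Use $|\xi|\le2\sqrt E$ and Cauchy–Schwarz.

(iii) The function $\psi(y)=|y|-\log(1+|y|)$ is even and convex. It satisfies $\psi(y)\le y-\log(1+y)$ for $y>-1$, and $\psi(y)\ge y^2/4$ for $|y|\le1$.

Put $m_r=2^r\lceil2\sqrt E\rceil$, and let $N$ be the largest integer with $2m_N\le\theta d/2$. For $0\le r\le N$, let $\bar\xi_r$ be the average of $\xi$ over the block
$$I_r=\{j+m_r,\dots,j+2m_r-1\}.$$
Between the indices $j$ and $j+2m_N$, consecutive zeros differ by at most $D/\sqrt d$, where $D=D(\theta)$.

Let $W_r$ be the contribution of $I_r\times I_{r+1}$ to (2). Jensen's inequality gives
$$W_r\ge2m_r^2\,\psi\Big(\frac{\sqrt d\,(\bar\xi_r-\bar\xi_{r+1})}{3Dm_r}\Big).$$
Since $W_r\le E\le m_r^2/4$, the argument of $\psi$ has modulus at most $1$. Therefore $W_r\ge d(\bar\xi_r-\bar\xi_{r+1})^2/(18D^2)$.

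As $\sum_rW_r\le E$, we get $|\bar\xi_0-\bar\xi_N|\le C_\theta\sqrt{NE/d}$. Also $|\bar\xi_N|\le|\xi|/\sqrt{m_N}\le C_\theta\sqrt{E/d}$. Averaging over $I_0$ gives
$$\lambda_j\ge h_j-2Dm_0/\sqrt d+\bar\xi_0.$$
Since $N\le\log_2d$, the claim follows. ∎

## 3. Trees, and the upper bound on $\ell_c$

We use embedded binary trees, as in Ráth [14]. Fix an integer $b\ge8$ and a length $L_0>0$. For $j\in\mathbb Z$ put $L_j=b^jL_0$, and let $\mathcal N_j$ be a maximal $L_j$-separated set containing $0$. A vertex of level $j$ is a point $y\in\mathcal N_j$. It carries the ball $B_y=B(y,6L_j)$.

In a *tree*, each vertex $y$ of level $j$ has two children of level $j-1$. Their balls are contained in $B_y$ and lie at distance at least $L_j$ from each other.

Fix a root of level $N$ and truncate at level $j$, so that there are $n=2^{N-j}$ leaves.

**(T1)** There are at most $(13b)^{2dn}$ such trees. Indeed, volume comparison leaves at most $(1+12b)^d$ choices for each child.

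**(T2)** Given one leaf, the other leaves split into groups of sizes $2^{i-1}$, $i\ge1$. The balls of group $i$ are at distance at least $L_{j+i}$ from the ball of the given leaf.

**Lemma 5.** Let $x\in\mathcal N_N$, and let $\Gamma$ be a connected set of diameter greater than $10L_N$ that meets $B(x,L_N)$. Then there is an infinite tree rooted at $x$ such that $\Gamma$ meets $B(y,L_j)$ for each vertex $y$ of level $j$.

*Proof.* Given such a vertex $y$, the set $\Gamma$ meets both $B(y,L_j)$ and $\partial B(y,5L_j)$. Choose a point of $\Gamma$ in each, and choose children within $L_{j-1}$ of these points. The requirements hold because $5L_j+7L_{j-1}\le6L_j$ and $4L_j-14L_{j-1}\ge L_j$. ∎

**Proof of the upper bound in Theorem 2.** In this proof the constants are absolute. Take $b=8$ and $L_0=1$. Let $\nu_j$ be the restriction of $\nu$ to $[L_j^{-2},64L_j^{-2})$, and let $\omega_j$ be its mass. On $[L_{j-1}^2,L_j^2]$ we have $K''\ge e^{-64}\omega_jL_j^{-4}$. Hence
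$$\sum_j\sqrt{\omega_j}\le C\kappa.$$

Let $f_j$ be independent fields with mixing measures $\nu_j$. By Dudley's bound,
$$\mathbb E\sup_{B(x,r)}|f_j|\le C\sqrt{\omega_jd}\,(1+r/L_j).$$
These bounds are summable, since also $\omega_j\le L_j^4\int\sigma^2d\nu$. So we may take $f=\sum_jf_j$, with locally uniform convergence.

Root the trees at $0\in\mathcal N_N$. For $j\le N$, let $S_j$ be the maximum, over trees truncated at level $j$, of
$$\frac1n\sum_{\text{leaves }y}\sup_{B_y}|f_j|.$$
The covariance of $f_j$ at distance $r$ is at most $\omega_je^{-r^2/(2L_j^2)}$. By (T2) and (G1), each such average has a sub-Gaussian upper tail about its mean, with variance parameter $C\omega_j/n$. By (T1), $\mathbb ES_j\le C\sqrt{\omega_jd}$. For $j>N$ the same bound holds for $S_j:=\sup_{B(0,6L_N)}|f_j|$.

Suppose that an unbounded component of $Z_\ell$ meets $B(0,L_N)$. In the tree of Lemma 5, each branch converges to a point of $Z_\ell$, and this point lies in all the balls of the branch. Averaging over a uniformly random branch gives $\ell\le\sum_jS_j$.

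For $\ell>0$, this event therefore has probability at most $C\kappa\sqrt d/\ell$, uniformly in $N$. If $\ell<\ell_c$, its probability tends to $1$ as $N\to\infty$. Hence $\ell_c\le C\kappa\sqrt d$. ∎

## 4. The smoothed field and its bad points

Let $F$ be the smooth centred Gaussian field on $\mathbb R^d\times[0,\infty)$ with
$$\mathbb EF(x,s)F(y,t)=K(\tau),\qquad\tau=\tfrac12(|r|^2+s+t),\quad r=x-y.$$
This kernel is a mixture of products of positive semidefinite kernels, so $F$ exists. We take $f=F(\cdot,0)$. Set
$$M=\nabla_x^2F-2(\partial_tF)I,\qquad a(t)=\sqrt{K''(t)},\qquad G(x,t)=M(x,t)/a(t).$$
For symmetric matrices $A,A'$, differentiation gives
$$\begin{aligned}&\mathbb E\big[\operatorname{tr}(AM(x,s))\operatorname{tr}(A'M(y,t))\big]\\&\qquad=2K''(\tau)\operatorname{tr}(AA')+4K'''(\tau)\,r^TAA'r+K''''(\tau)(r^TAr)(r^TA'r).\end{aligned}\tag{3}$$
In particular, **each $G(x,t)$ is exactly a GOE matrix**. This is a form of the familiar GOE structure of isotropic Hessians [7].

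For $0\le m\le2j$, Cauchy–Schwarz and the moment assumption give
$$|K^{(j)}(\tau)|\,|r|^m\le C_j\int\sigma^{j-m/2}e^{-\sigma|r|^2/4}d\nu\le C_jK(|r|^2/2)^{1/2}\le C_j(1+|r|)^{-\beta}.\tag{4}$$

### Parameters

Fix $\varepsilon>0$, small in terms of $K$ only, and define $T$ by $a(T)=\varepsilon$. Since $K''(t)\le Ct^{-2}K(t/2)$, we have $a(t)\le Ct^{-1-\beta/2}$. Thus $\kappa<\infty$ and $1\le T\le C/\varepsilon$. Put $\alpha=\beta/(4+2\beta)$. Integrating $\min(\varepsilon,Ct^{-1-\beta/2})$ and using (1), we obtain
$$\int_T^\infty a\le C\varepsilon^{2\alpha},\qquad K(T)^{1/4}\le C\varepsilon^\alpha.\tag{5}$$

With a large constant $C_1=C_1(K)$, set
$$J=\lceil T/\varepsilon^4\rceil,\qquad\delta=T/J,\qquad R=\varepsilon^{-4-2/\beta},\qquad E=C_1d\log(1/\varepsilon).$$
Then $\varepsilon^4/2\le\delta\le\varepsilon^4$, and
$$J\delta^{3/2}\le C\varepsilon,\qquad J\sqrt\delta\le R-1.\tag{6}$$
Use the trees of §3 with $L_0=R$ and with $b$ so large that $b^\beta\ge4$. Let $\mathcal X$ be a maximal $\delta$-separated subset of $\mathbb R^d$.

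A point $x$ is **bad** if one of the following holds.

1. $|F(x,T)|>K(T)^{1/4}\sqrt E$.
2. $\|D^jF(x,t)\|>\sqrt E$ for some $1\le j\le3$ and $t\in[0,T]$. The norm is that of a $j$-linear form on $\mathbb R^{d+1}$.
3. $x\in\mathcal X$ and $W(\lambda(G(x,t)))>E$ for some $t\in\{\delta,2\delta,\dots,T\}$.

Let $\mathcal B$ be the union of the balls $B(y,2R)$ over those $y\in\mathcal N_0$ for which $B(y,R)$ contains a bad point. This union is locally finite. A point outside $\mathcal B$ has no bad point within distance $R$. A point of $\mathcal B$ has one within distance $3R$.

**Lemma 6.** If $C_1$ is large enough, then almost surely the largest diameter of a component of $\mathcal B$ meeting $B(0,L)$ is $o(L)$ as $L\to\infty$.

*Proof.* Fix a tree truncated at level $0$, a set of $n$ of its leaves, and one of the three types. We claim that
$$\mathbb P(\text{each of these $n$ leaf balls contains a bad point of this type})\le e^{-cEn}.\tag{7}$$
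By (T2), the sum of $\operatorname{dist}^{-\beta}$ from one leaf ball to all the others is at most
$$\sum_{i\ge1}2^{i-1}(Rb^i)^{-\beta}\le R^{-\beta}\le\varepsilon^2.\tag{8}$$

*Types 1 and 2.* The process $K(T)^{-1/4}F(\cdot,T)$ has covariance at most $K(|r|^2/2)^{1/2}$. Its increments have variance at most
$$|K'(T)|K(T)^{-1/2}|r|^2\le a(T)|r|^2\le|r|^2.$$

For type 2, consider the process $D^jF(x,t)[u_1,\dots,u_j]$, with unit vectors $u_i$. A covariance of two directional derivatives of order at most four is a sum of boundedly many terms, each bounded by (4). So this process has covariances at most $C(1+|r|)^{-\beta}$ in modulus. For each $j$, its canonical metric is at most $C$ times the Euclidean metric in all the parameters.

In both cases, the index set over a leaf ball has covering numbers at most $(CR/\rho)^{Cd}$ at radius $\rho$. By Dudley's bound, the expected supremum of the modulus is at most $C\sqrt{d\log R}$, which is at most $\sqrt E/2$ for large $C_1$. Now (8) and (G1) give (7).

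*Type 3.* There are at most $\varepsilon^{-Cdn}$ ways to choose a point of $\mathcal X$ and a time for each of the $n$ balls. Fix one choice, and view the $n$ matrices $G$ as vectors with the Frobenius inner product. Each has covariance $2\,\mathrm{Id}$.

By (3), (4) and $a\ge\varepsilon$ on $[0,T]$, their cross-covariances have operator norm at most $C\varepsilon^{-2}|r|^{-\beta}$. By (8), we can apply (G2) with some $p=p(K)$. With Lemma 4(i), the probability in (7) is at most
$$\varepsilon^{-Cdn}\big(2^de^{-E/2}\big)^{n/p}.$$
This proves (7) for large $C_1$.

Now suppose that a component of $\mathcal B$ of diameter greater than $10L_N$ meets $B(x,L_N)$, where $x\in\mathcal N_N$. By Lemma 5, some tree rooted at $x$ has a bad point in each of its $2^N$ leaf balls of level $0$. At least a third of these points have the same type. By (T1) and (7), this has probability at most
$$(13b)^{2d2^N}\cdot3\cdot2^{2^N}e^{-cE2^N/3}\le e^{-2^N}\tag{9}$$
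for large $C_1$.

There are at most $(CN)^d$ roots in $B(0,(N+1)L_N)$. By Borel–Cantelli, for all large $N$ every component meeting $B(0,NL_N)$ has diameter at most $10L_N$. The lemma follows. ∎

## 5. Lifting a surface

Let $S$ be a smooth $k$-manifold, possibly noncompact or with boundary.

**Lemma 7.** Let $Q$ be a locally Lipschitz map from $S$ to the symmetric $d\times d$ matrices. Suppose that each $Q(s)$ has at least $k+1$ positive eigenvalues. Then there is a locally Lipschitz map $v$ from $S$ to the unit sphere with $v^TQv>0$ everywhere.

*Proof.* The positive part $Q_+$ is the metric projection of $Q$ onto the positive semidefinite cone. It is therefore locally Lipschitz, and it has rank at least $k+1$.

Near any point of $S$, some fixed minor of $Q_+$ of size $k+1$ is invertible. Solving the corresponding $k+1$ equations shows that, locally in $s$, the union of the kernels of $Q_+(s)$ lies in a locally Lipschitz image of a subset of $\mathbb R^k\times\mathbb R^{d-k-1}$. Hence $\bigcup_s\ker Q_+(s)$ is a null set in $\mathbb R^d$.

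Choose $w$ outside this set and put $v=Q_+w/|Q_+w|$. ∎

**Lemma 8.** Let $k\le d-2$, and let $\varphi_0:S\to\mathbb R^d\setminus\mathcal B$ be locally Lipschitz. Then there is a continuous map $\varphi:S\to\mathbb R^d$ with $|\varphi-\varphi_0|\le R$ and
$$f\circ\varphi\ge\kappa\,q_{k+2}(E)-C\varepsilon^\alpha\sqrt E.$$

*Proof.* Write $q=q_{k+2}(E)$ and $t_i=T-i\delta$. For $0\le i<J$ we construct locally Lipschitz maps $\varphi_{i+1}=\varphi_i+\sqrt\delta\,v_i$ with $|v_i|=1$. By (6), the unit ball about $y=\varphi_i(s)$ contains no bad point.

Compare $y$ with a point of $\mathcal X$ within distance $\delta$. The two values of $M(\cdot,t_i)$ differ by at most $3\delta\sqrt E$ in operator norm. Therefore
$$\lambda_{k+2}(M(y,t_i))>\mu_i:=a(t_i)q-4\delta\sqrt E.$$

Let $g=\nabla_xF(y,t_i)$ and
$$Q(s)=M(y,t_i)-\mu_iI-\delta^{-2}gg^T.$$
The rank-one term removes at most one positive eigenvalue. Lemma 7 thus gives $v=v_i$ with
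$$v^TMv>\mu_i+\delta^{-2}(g\cdot v)^2.$$

By Taylor's formula,
$$\begin{aligned}F(y+\sqrt\delta\,v,t_i-\delta)-F(y,t_i)&\ge\sqrt\delta\,g\cdot v+\tfrac\delta2v^TMv-C\delta^{3/2}\sqrt E\\&\ge\tfrac\delta2a(t_i)q-C\delta^{3/2}\sqrt E.\end{aligned}$$
The second line uses $\sqrt\delta\,u+u^2/(2\delta)\ge-\delta^2/2$, valid for every real $u$.

Put $\varphi=\varphi_J$ and sum over $i$:
$$f\circ\varphi\ge-K(T)^{1/4}\sqrt E+\frac q2\sum_{i<J}\delta a(t_i)-CJ\delta^{3/2}\sqrt E.$$
Since $a$ decreases, the Riemann sum is within $\delta a(0)$ of $\int_0^Ta$. Lemma 4(ii) gives $|q|\le C\sqrt E$. The claim now follows from (5) and (6). ∎

## 6. Proofs of Theorems 1 and 2

Call a $k$-crossing at scale $L$ **strong** if it lies in $\{|x''|\le L/2\}$ and its boundary lies in $\{|x'|\ge3L/2\}$.

**Proposition 9.** There is $C_2=C_2(K)$ with the following property. Let $1\le k\le d-2$ and $0<\eta\le1/2$. Put
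$$E_\eta=C_2d\log(1/\eta),\qquad\ell=\kappa\,q_{k+2}(E_\eta)-\eta\sqrt d.$$
Then almost surely $Z_\ell$ contains a strong $k$-crossing at every large scale. If $k=1$, it almost surely has an unbounded component.

*Proof.* Take $\varepsilon=c\eta^{2/\alpha}$ with $c$ small. The error in Lemma 8 is then at most $\eta\sqrt d$, and $E\le E_\eta$ if $C_2$ is large. It remains to find surfaces that avoid $\mathcal B$.

Let $\mathcal C$ be the union of the components of $\mathcal B$ that meet the disc $\{|x'|\le2L,\ x''=0\}$. By Lemma 6, for large $L$ the set $\mathcal C$ is compact and lies in $\{|x''|\le L/20\}$. The set $\mathcal B\setminus\mathcal C$ is closed.

Choose a smooth compactly supported function $\chi:\mathbb R^d\to[0,1]$ equal to $1$ on $\mathcal C$ and to $0$ on $\mathcal B\setminus\mathcal C$. With a unit vector $e\in\mathbb R^{d-k}$, define on $\{|x'|\le2L\}$
$$P(x)=x''-\tfrac L{10}\chi(x)e.\tag{10}$$
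This map is proper and has no zero in $\mathcal B$.

Choose a sufficiently small $w$ that is a regular value both of $P$ and of its restriction to $\{|x'|=2L\}$. Then $S=P^{-1}(w)$ is a compact $k$-manifold disjoint from $\mathcal B$. It lies in $\{|x''|\le L/5\}$, and its boundary lies in $\{|x'|=2L\}$.

For fixed $x'$, the map $P(x',\cdot)$ is the identity outside a compact set, so it has degree one. Hence a generic fibre of the projection $S\to\{|x'|\le2L\}$ has an odd number of points. In other words, this projection has degree one modulo $2$.

Apply Lemma 8 to the inclusion of $S$. When $L\ge4R$, the image of the fundamental chain of $S$ is a strong $k$-crossing in $Z_\ell$.

For the last assertion, fix a coordinate plane. By Lemma 6, for all large $N$ the set $\mathcal B$ crosses neither $[0,2^{N+1}]\times[0,2^N]$ nor $[0,2^N]\times[0,2^{N+1}]$ in the short direction. By planar duality, its complement crosses both in the long direction. These crossings join up to an unbounded polygonal path. Apply Lemma 8 with $S=[0,\infty)$. ∎

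**Lemma 10.** A $k$-crossing $c$ at scale $L$ meets every strong $(d-k)$-crossing $c^*$ at scale $L$ for which the roles of $x'$ and $x''$ are exchanged.

*Proof.* For $s\in[0,1]$, map $c\times c^*$ to $\mathbb R^d$ by
$$(x,y)\mapsto(x'-sy',\ sx''-y'').$$
On $\partial c\times c^*$ we have $|x'|>|y'|$. On $c\times\partial c^*$ we have $|y''|>|x''|$. So these maps define a class in $H_d(\mathbb R^d,\mathbb R^d\setminus\{0\})$ that does not depend on $s$.

At $s=0$ this class is the product of two generators, so it is nonzero. Hence the map with $s=1$ vanishes somewhere, which means $x=y$. ∎

Apply Proposition 9 to $f$ in degree $k$ and to $-f$ in degree $d-k$. With Lemma 10 we obtain
$$\ell_k^-\ge\kappa\,q_{k+2}(E_\eta)-\eta\sqrt d\qquad(1\le k\le d-2),\tag{11}$$
$$\ell_k^+\le-\kappa\,q_{d-k+2}(E_\eta)+\eta\sqrt d\qquad(2\le k\le d-1).\tag{12}$$

**Proof of Theorem 1.** (a) Fix $\eta$ and use Lemma 4(ii) with
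$$m=\min(\lfloor\sqrt d\rfloor,\ k-1,\ d-k-1).$$
Since $m\to\infty$ and $m=o(d)$, we get $q_{k+2}(E_\eta)\ge z_k-o(\sqrt d)$ and $q_{d-k+2}(E_\eta)\ge-z_k-o(\sqrt d)$. Insert these bounds in (11) and (12), and let $\eta\to0$.

(b) Take $\eta=d^{-1/2}$, so that $E_\eta$ has order $d\log d$. Lemma 4(iii), interlacing and the gap bound give the same two inequalities with $O(\log d)$ in place of $o(\sqrt d)$.

(c) For the lower bound, use (11) and Lemma 4(ii) with $m=\lfloor\sqrt d\rfloor$. Let $d\to\infty$ and then $\eta\to0$. For the upper bound, use (12) with $\eta=1/k$ and Lemma 4(ii) with $m=k-1$. ∎

**Proof of the lower bound in Theorem 2.** Proposition 9 gives $\ell_c\ge\kappa q_3(E_\eta)-\eta\sqrt d$. For fixed $\eta$, Lemma 4(ii) with $m=\lfloor\sqrt d\rfloor$ gives $q_3(E_\eta)\ge(2-o(1))\sqrt d$. Let $\eta\to0$. ∎

## 7. Proof of Theorem 3

### (a) The torus

On $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$, take the field with the periodized covariance, and consider the map $H_k(Z_\ell)\to H_k(\mathbb T_L)$. Let $\ell_k^-$ be the supremum of the levels at which this map is onto with probability tending to $1$ as $L\to\infty$. Let $\ell_k^+$ be the infimum of the levels at which it is zero with probability tending to $1$.

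Periodize the covariance of $F$ in the space variable, and keep $d$ and $\varepsilon$ fixed. The covariances of $F$ and its derivatives differ from their Euclidean values at the shortest displacement by $O(L^{-p})$, for every $p$. The law of each $G(x,t)$ converges to the GOE in total variation. So for large $L$ the estimates in the proof of Lemma 6 hold with doubled constants, using nets on the torus and trees with $6L_N\le L/4$.

Apply (9) with $N=\lceil\log_2((d+1)\log L)\rceil$ and sum over the $O(L^d)$ roots. With probability tending to $1$, all components of $\mathcal B$ have diameter at most $10L_N=o(L)$.

For each coordinate $k$-torus $\{x''=0\}$, formula (10) now defines a map to $(\mathbb R/L\mathbb Z)^{d-k}$. This map is homotopic to the projection and has no zero in $\mathcal B$. The preimage of a regular value near $0$ is therefore homologous to the coordinate torus and avoids $\mathcal B$. Lemma 8 moves it by a homotopy into $Z_\ell$, with $\ell$ as in Proposition 9. The coordinate tori generate $H_k(\mathbb T_L)$, so (11) holds.

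The intersection pairing is nondegenerate. Hence a set disjoint from representatives of all $(d-k)$-classes carries no nonzero $k$-class, which gives (12). Theorem 1 follows from (11) and (12) as before.

### (b) Monochromatic waves

Scale the wave so that $\Delta f=-d\,f$. Its covariance is $K_d(|x-y|^2/2)$, where $K_d(t)={}_0F_1(;d/2;-d\,t/2)$. In particular $K_d''(0)=d/(d+2)$. The Poisson integral formula for Bessel functions gives
$$K_d^{(j)}(\rho^2/2)=(-1)^jc_{j,d}\,\mathbb Ee^{i\rho X},\qquad0<c_{j,d}\le1,$$
where $X$ has density proportional to $(1-s^2/d)_+^{(d+2j-3)/2}$.

For $d\ge50$ and $j\le8$, this density and its first ten derivatives are bounded by $C(1+|s|)^{10}e^{-s^2/4}$. Integration by parts gives $|K_d^{(j)}(\rho^2/2)|\le C(1+\rho)^{-10}$, with an absolute constant. This replaces (4), with $\beta=1$.

Set
$$F(x,t)=e^{-t/2}f(x),\qquad a(t)=\sqrt{\tfrac d{d+2}}\,e^{-t/2}.$$
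Then $M=e^{-t/2}(\nabla^2f+fI)$ is traceless. For traceless $A,A'$, formula (3) holds with $e^{-(s+t)/2}K_d^{(j)}(|r|^2/2)$ in place of $K^{(j)}(\tau)$. Thus $G=M/a$ has the law of the traceless part of a GOE matrix. Subtracting the mean of the eigenvalues does not increase $W$, so Lemma 4(i) still holds.

Apply (G2) in the space of traceless matrices, and define type 1 by $|f(x)|>\sqrt E$. At points that are not bad, $|F(x,T)|\le2\varepsilon\sqrt E$. The rest of §§4–6 is unchanged, with $\kappa$ replaced by
$$\frac12\int_0^\infty a=1-O(1/d).$$
This gives Theorem 1 and the lower bound on $\ell_c$.

Finally, $\{f>\sqrt E\}\subset\mathcal B$. Lemma 6 with a fixed $\varepsilon$ therefore gives $\ell_c\le C\sqrt d$. ∎
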